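\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\id{\mathrm{id}}
\def\co{\colon\thinspace}

\begin{document}

\title{Coisotropic surgery and maximal contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, in each odd dimension at least three, a Stein fillable contact manifold to which every closed contact manifold of that dimension is Weinstein cobordant. Thus all connected contact manifolds of a given dimension come from a single one by coisotropic surgeries alone. This answers a question left open by Conway and Etnyre and by Lazarev.
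\end{abstract}

\maketitle

\section{Introduction}

Ding and Geiges \cite{DG} presented every contact $3$--manifold by Legendrian $(\pm1)$--surgeries on the standard sphere. Conway and Etnyre \cite[Theorem~1.1]{CE} extended this to all dimensions, using surgeries on isotropic and on coisotropic spheres. In these presentations the surgeries of both kinds depend on the manifold being presented. We show that the isotropic ones can be performed once and for all.

\begin{theorem}\label{surgery}
For every $n\ge2$ there is a contact $(2n-1)$--manifold $(Y,\zeta)$, obtained from $(S^{2n-1},\xi_{std})$ by isotropic surgeries, such that every connected contact $(2n-1)$--manifold is obtained from $(Y,\zeta)$ by coisotropic surgeries alone.
\end{theorem}

Contact manifolds are closed and co-oriented unless a boundary is mentioned. Theorem~\ref{surgery} is the surgery form of the following result.

\begin{theorem}\label{main}
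For every $n\ge2$ there is a connected Stein fillable contact $(2n-1)$--manifold $(Y,\zeta)$ such that every contact $(2n-1)$--manifold admits a Weinstein cobordism to $(Y,\zeta)$.
\end{theorem}

\begin{remark}
Bowden, Crowley, and Stipsicz \cite{BCS} proved the analogue of Theorem~\ref{main} for almost-contact manifolds of dimension at least $5$. For contact manifolds, Lazarev \cite{Laz} showed that every \emph{finite} collection has a common upper bound, and Conway and Etnyre gave another proof. Both leave open whether there is a maximal element, see \cite[Remark~1.8]{CE}. Moreno and Zhou \cite[Section~7]{MZ} ask the same for exact cobordisms. Theorem~\ref{main} answers both questions. To our knowledge it is new even in dimension $3$.
\end{remark}

\begin{remark}
Neither half of Theorem~\ref{surgery} can be dropped. Isotropic surgeries on the sphere produce only fillable manifolds. Coisotropic surgeries on the sphere do not produce $\partial D^*S^n$, since $D^*S^n$ would then be a subdomain of a Weinstein filling of the sphere, and these fillings are balls \cite{McD}.
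\end{remark}

\begin{cor}\label{fillings}
Let $(Y,\zeta)$ be as in Theorem~\ref{main}.
\begin{enumerate}
\item Every Weinstein domain of dimension $2n$ is a subdomain of a Weinstein filling of $Y$, and also of a Weinstein cobordism from $Y$ to itself. In particular, $Y$ has Stein fillings with arbitrarily large $b_n$.
\item There is a symplectic cap $C$ such that every contact $(2n-1)$--manifold is capped by the union of $C$ and a Weinstein cobordism.
\end{enumerate}
\end{cor}

\begin{remark}
Contact $3$--manifolds with arbitrarily large Stein fillings were found by Baykur and Van Horn-Morris \cite{BVHM}. In higher dimensions, Lazarev \cite{Laz} gave manifolds with any finite number of fillings, and Oba \cite{Oba} and Zhou \cite{Zhou} gave infinite families of fillings. The Betti numbers in each of these higher-dimensional families are bounded.
\end{remark}

The proof is by induction on $n$. In Section~\ref{alg} we find one open book such that every contact manifold is cobordant to an open book with the same page and a power of the same monodromy. These powers are cobordant to the manifolds $\partial(F\times\Sigma_g)$, where $F$ is a fixed Weinstein domain and $\Sigma_g$ is the surface of genus $g$ with one boundary component. In Section~\ref{genus} we bound this last sequence. The part $\partial F\times\Sigma_g$, which is where $g$ enters, depends only on $\partial F$. On the other hand, the number of commutators that each handle of $\Sigma_g$ can absorb grows with $F$. By induction we can make $F$ large while keeping $\partial F$ fixed, and this lets us roughly halve $g$ by a Weinstein cobordism.

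\begin{remark}
The idea of hiding monodromy in commutators over a base of positive genus comes from \cite{BKM,BVHM}. Exchanging copies of a subdomain is modeled on the swap maps of \cite{BMV}, and identity \eqref{bip} below is the displacement trick of Burago, Ivanov, and Polterovich \cite{BIP}. The contact forms in Section~\ref{periodic} are variants of those of Bourgeois \cite{Bou} and of their branched covers, studied by Gironella \cite{Gir}. For $n\ge3$ we rely on the preprints \cite{BCHH,BHH} on convex hypersurfaces and the Giroux correspondence, through Theorems~\ref{cht} and~\ref{gc}. For $n=2$ the classical results of Giroux \cite{G91,G02} suffice in their place.
\end{remark}

\section{Background}

\subsection{Weinstein cobordisms}
Write $M\prec M'$ if there is a Weinstein cobordism from $M$ to $M'$. We allow disconnected manifolds and $0$--handles. For Weinstein domains, $F\subset F'$ means that $F$ is a \emph{subdomain}: up to Weinstein homotopy, $F'$ is obtained from $F$ by attaching Weinstein handles. Every Weinstein domain is homotopic to a Stein domain \cite{CiEl}.

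\begin{theorem}[Etnyre and Honda \cite{EH}; Conway and Etnyre {\cite[Proposition~4.2]{CE}}]\label{tofill}
Every contact manifold is Weinstein cobordant to a Weinstein fillable one.
\end{theorem}

We use two further standard facts. First, if $F\subset F_1$ and $F\subset F_2$, then $F_1$ and $F_2$ are subdomains of a common domain, compatibly along $F$ \cite[Theorem~1.1]{Laz}. We call this \emph{amalgamation}. Second, let $W$ be a Stein domain and let $W_0\subset\operatorname{int}W$ be a union of components of a regular sublevel set of a strictly plurisubharmonic function on $W$. Then $W_0$ is a subdomain of $W$. To see this, take the regularized maximum of that function and a steep defining function for $W$.

\subsection{Liouville sums and open books}
A \emph{Weinstein hypersurface} in $M^{2n-1}$ is an embedded Weinstein domain $(E^{2n-2},\lambda)$ on which some contact form restricts to $\lambda$. It has a neighborhood $(E\times[-\epsilon,\epsilon],dt+\lambda)$, whose slices we call \emph{parallel copies} of $E$. Write $(M,E)\prec(M',E)$ if there is a cobordism whose handles are attached away from $E$. Any Weinstein cobordism can be arranged in this way. Indeed, $E$ shrinks into a neighborhood of its skeleton, and the skeleton and the attaching spheres have dimension at most $n-1$.

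\begin{theorem}[Avdek \cite{Avd}]\label{avdek}
Suppose $M$ contains two disjoint copies of a Weinstein hypersurface $E$. Remove standard neighborhoods of them and glue the resulting boundaries, the top of each to the bottom of the other. The result is a contact manifold $M'$ with $M\prec M'$. The cobordism has one $(k+1)$--handle for each $k$--handle of $E$.
\end{theorem}

We say that $M'$ is obtained by attaching an \emph{$E$--band}. When the copies lie in different manifolds $M$ and $Z$ we write $M\#_EZ$. We write $M\#_E^gZ$ for the sum of $M$ with $g$ copies of $Z$ along $g$ parallel copies of $E$ in $M$. Parallel copies of $E$ survive in all these manifolds.

Let $G(F)$ be the group of isotopy classes of compactly supported symplectomorphisms of the completion of $F$. An inclusion $F\subset F'$ induces a homomorphism $G(F)\to G(F')$, which we leave out of the notation. A \emph{positive word} is a product of right-handed Dehn twists along exact Lagrangian spheres. For $\phi\in G(F)$ let $B_g(F,\phi)$ be the contact manifold obtained by gluing $\partial F\times\Sigma_g$ to the mapping torus of $\phi$, as in \cite{BVHM,Zhou}. Thus $B_0(F,\phi)$ is the usual open book, and
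\[
B_g(F):=B_g(F,\id)=\partial(F\times\Sigma_g).
\]
Its pages are Weinstein hypersurfaces.

\begin{lemma}\label{rules}
The following hold.
\begin{enumerate}
\item If $(Z,E)\prec(Z',E)$, then $M\#_EZ\prec M\#_EZ'$.
\item If $E\subset F$ and $F$ is a hypersurface in $M$ and in $Z$, then $M\#_EZ\prec M\#_FZ$.
\item After a band is attached along $E_0$ and $E_1$, any finite set of parallel copies just above $E_0$ can be isotoped to parallel copies just below $E_1$.
\item $B_g(F,\phi)\#_FB_{g'}(F,\phi')=B_{g+g'}(F,\phi\phi')$.
\item If $F\subset F'$ and $w\in G(F')$ is a positive word, then $B_0(F,\phi)\prec B_0(F',\phi w)$. Also $B_g(F)\prec B_g(F')$.
\item If $c$ is a product of $g$ commutators in $G(F)$, then $B_0(F,c\phi)\prec B_g(F,\phi)$.
\end{enumerate}
The cobordisms from $B_0$ in (5) and (6) can be taken relative to a page $F$.
\end{lemma}

\begin{proof}
Items (1)--(4) follow from the construction in Theorem~\ref{avdek}. For (2), order the handles of $F$ so that those of $E$ come first. For (3), move the copies in the $t$--direction through the gluing region.

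In (5), enlarging the page amounts to attaching subcritical handles along the binding, and each Dehn twist is a Legendrian surgery. The second claim holds because $F\times\Sigma_g\subset F'\times\Sigma_g$.

For (6), there is an $F$--bundle over $\Sigma_g$ with boundary monodromy $c^{-1}$. It is built from $F\times D^2$ with $2g$ bands, so it is a Weinstein filling of $B_g(F,c^{-1})$. Now apply (4).
\end{proof}

\subsection{Convex hypersurfaces and the Giroux correspondence}
A convex hypersurface is \emph{Weinstein convex} if its positive and negative regions $R_\pm$ are Weinstein. A supporting open book is \emph{strongly Weinstein} if all its pages are Weinstein, with birth-death points allowed.

\begin{theorem}[Breen, Christian, Honda, and Huang {\cite[Section~1]{BCHH}}; see also {\cite[Section~1.2]{BHH}}]\label{cht}
Every closed hypersurface in a contact manifold can be $C^0$--approximated by a Weinstein convex one. Every compact contact manifold with Weinstein convex boundary is supported by a strongly Weinstein partial open book.
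\end{theorem}

Apply the second statement to the complement of a standard neighborhood of a Weinstein hypersurface $E$, and glue the neighborhood back in. This gives a strongly Weinstein open book in which $E$ is a subdomain of a page.

\begin{theorem}[Breen, Honda, and Huang {\cite[Section~1.1]{BHH}}]\label{gc}
Any two strongly Weinstein open books of a contact manifold are related by conjugations, Weinstein homotopies, and positive stabilizations and destabilizations along regular Lagrangian disks.
\end{theorem}

\begin{theorem}[Giroux and Pardon {\cite[Theorem~1.5]{GP}}]\label{gp}
After a deformation, every Stein domain is the total space of a holomorphic Lefschetz fibration over the disk with Stein fibers.
\end{theorem}

The open book on the boundary of such a fibration is strongly Weinstein \cite[Section~1.3]{BHH}. Its vanishing cycles are \emph{regular}, that is, they are zero sections of subdomains $D^*S^{n-1}$ of the fiber. Indeed, in a fiber close to a singular one, the Milnor fiber is a sublevel set of a plurisubharmonic function, and transport through regular fibers is a Weinstein homotopy. The sphere created by a stabilization along a regular disk is regular too.

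\section{Commutators}

\subsection{Shifting a subdomain}
\begin{lemma}\label{shift}
Let $E$ be a Weinstein domain and $m\ge2$. There are a domain $E^+\supset E_0\sqcup\dots\sqcup E_{m-1}$, where each $E_i$ is a copy of $E$, and $\sigma\in G(E^+)$ with the following property. If $\phi\in G(E)$ and $\phi_i$ is its copy on $E_i$, then $\sigma\phi_i\sigma^{-1}=\phi_{i+1}$ for $0\le i\le m-2$. Consequently
\begin{equation}\label{bip}
\phi_0^m=[u,\sigma]\,\phi_0\phi_1\cdots\phi_{m-1},\qquad\text{where } u=\prod_{i}\phi_i^{\,m-1-i}.
\end{equation}
\end{lemma}

\begin{proof}
Take $\pi\co E\to D^2$ as in Theorem~\ref{gp}. Choose $r_0<r_1<1$ with all critical values in $\{|z|<r_0\}$. For $|a|\le r_1$ consider the cyclic branched cover
\[
E^a=\{(e,x)\in E\times\C:\pi(e)=x^m-a\}.
\]
It is smooth near its boundary for all these $a$, and smooth everywhere when $|a|=r_1$. We get a loop of Stein domains over $|a|=r_1$ whose family of contact boundaries extends over the disk. By Gray's theorem the monodromy of this loop is an element $\sigma\in G(E^+)$, where $E^+=E^{r_1}$.

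For $|a|=r_1$ the part of $E^a$ where $|\pi|\le r_0$ is a subdomain consisting of $m$ copies of $\pi^{-1}(|z|\le r_0)\simeq E$. Going around the loop permutes these copies cyclically and does not change the coordinate $e$. This proves the first claim. The $\phi_i$ commute, so $[u,\sigma]=u\,(\sigma u\sigma^{-1})^{-1}=\phi_0^{m-1}\phi_1^{-1}\cdots\phi_{m-1}^{-1}$, which is \eqref{bip}.
\end{proof}

\subsection{Monodromies as products of commutators}
Fix $n\ge3$. Take the direct sum of the abelianizations of $G(F)$ over all Weinstein domains $F$ of dimension $2n-2$. Let $\mathcal A$ be its quotient by the relations $\psi=\iota_*\psi$, for all inclusions of subdomains $\iota$, including Weinstein homotopies. All Dehn twists along regular spheres have the same class $t\in\mathcal A$.

\begin{lemma}\label{stable}
If $\phi\in G(F)$ has class $0$ in $\mathcal A$, then $\phi$ is a product of commutators in $G(F')$ for some $F'\supset F$.
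\end{lemma}

\begin{proof}
The vanishing uses finitely many domains $F_j$, one of which is $F$, and finitely many inclusions. Let $D$ be the disjoint union of two copies of each $F_j$. Consider the following pairs of disjoint isomorphic subdomains of $D$:
\begin{itemize}
\item the two copies of each $F_j$;
\item for each inclusion $\iota\co F_j\to F_k$ that is used, the first copy of $F_j$ and the image of $\iota$ in the second copy of $F_k$.
\end{itemize}
For each pair, amalgamate along it with the domain of Lemma~\ref{shift} for $m=2$. In the resulting domain $F'$, the two members of each pair induce conjugate homomorphisms to $G(F')$. So the map to the abelianization of $G(F')$ defined by the first copies kills all the relations used. Hence it kills $\phi$.
\end{proof}

\begin{proposition}\label{comm}
Let $E$ be a Weinstein hypersurface in a contact manifold $Z^{2n-1}$, $n\ge2$. There are $E'\supset E$ and a product of commutators $\mu\in G(E')$ such that $(Z,E)\prec(B_0(E',\mu),E)$, where on the right $E$ lies in a page.
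\end{proposition}

\begin{proof}
If $n=2$, choose an open book with $E$ in a page, and enlarge the page to a connected surface of genus at least $3$. The mapping class group of such a surface is perfect \cite[Section~5.1]{FM}, so Lemma~\ref{rules}(5) gives the result.

Let $n\ge3$. For a contact manifold $M$ with strongly Weinstein open book $(P,\phi)$, set
\[
I(M)=[\phi]+(-1)^n\chi(P)\,t\in\mathcal A.
\]
A stabilization adds $t$ to $[\phi]$ and $(-1)^{n-1}$ to $\chi(P)$. So $I(M)$ depends only on $M$, by Theorem~\ref{gc}. A Lefschetz fibration $W$ as in Theorem~\ref{gp}, with fiber $P$ and $k$ critical points, has $[\phi]=kt$ and $\chi(W)=\chi(P)+(-1)^nk$. Hence for every Weinstein domain $W^{2n}$,
\begin{equation}\label{chi}
I(\partial W)=(-1)^n\chi(W)\,t.
\end{equation}

We claim that $t$ has finite order. By \cite[Corollary~1.11]{Laz}, two Weinstein domains with almost contactomorphic boundaries are diffeomorphic to Weinstein domains with contactomorphic boundaries. As recalled in the proof of that corollary, there is an $(n-1)$--connected Weinstein domain with $b_n>0$ whose boundary is almost contactomorphic to the standard sphere. Comparing it with the ball gives one contact manifold with two Weinstein fillings of different Euler characteristics. The claim now follows from \eqref{chi}.

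By Theorem~\ref{tofill} we may assume that $Z$ is Weinstein fillable. Choose a strongly Weinstein open book $(P,\phi)$ for $Z$ with $E\subset P$. By \eqref{chi}, $[\phi]$ is a multiple of $t$, so $[\phi]+jt=0$ for some $j\ge0$. Let $\tau$ be the Dehn twist on the second summand of $P\natural D^*S^{n-1}$. By Lemma~\ref{stable}, $\mu=\phi\tau^j$ is a product of commutators in some $E'\supset P\natural D^*S^{n-1}$. Apply Lemma~\ref{rules}(5).
\end{proof}

\section{Bounding the genus}\label{genus}

In this section $n\ge2$, and we make the following assumption.
\begin{quote}
$(*)$ There is a connected contact $(2n-3)$--manifold $N$ such that every Weinstein domain of dimension $2n-2$ is a subdomain of a Weinstein filling of $N$.
\end{quote}
For $n=2$ this holds with $N=S^1$. For $n\ge3$ it follows from Theorem~\ref{main} in dimension $2n-3$.

\begin{proposition}\label{bound}
Assume $(*)$, and let $F_0$ be a Weinstein domain of dimension $2n-2$. There is a connected Weinstein fillable contact manifold $Y$ with $B_g(F_0)\prec Y$ for all $g\ge0$.
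\end{proposition}

\subsection{Cutting out a block}
Let $S\subset M$ be a Weinstein convex hypersurface. Let $V$ be a compact contact manifold with two convex boundary components, a bottom and a top, each identified with $S$. Let $M_V$ be the result of cutting $M$ along $S$ and inserting $V$. Let $Z$ be the result of gluing the top of $V$ to its bottom. The positive region $R_+$ of $S$, with a collar removed, is a Weinstein hypersurface in both $M$ and $Z$.

\begin{lemma}\label{cut}
Attaching an $R_-$--band to $M_V$, along the copies of $R_-$ at the bottom and top of $V$, gives $M\#_{R_+}Z$. In particular $M_V\prec M\#_{R_+}Z$. Nothing is changed outside small neighborhoods of the two copies of $S$.
\end{lemma}

\begin{proof}
Let $\Gamma=\partial R_\pm$ be the dividing set. Consider an oriented surface $A$ with corners whose sides are alternately \emph{cuts} and arcs labeled $+$ or $-$, each cut joining a $+$ arc to a $-$ arc. Choose a Liouville form $\beta$ on $A$ that is positive on the labeled arcs and equals $p\,dq$ near each cut $\{q=0,\ |p|\le1\}$, with the $+$ arc at $p=1$. Set
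\[
S(A)=(\Gamma\times A)\cup(R_+\times\partial_+A)\cup(R_-\times\partial_-A).
\]
Give this the contact form obtained by adding $\beta$ to the contact form of $\Gamma$ and to the Liouville forms of $R_\pm$. Near a $\pm$ arc, $S(A)$ is part of the boundary of $R_\pm\times A$, and we round corners accordingly.

Each cut gives a convex boundary component $S$, and a rectangle gives an invariant neighborhood of $S$. Attaching a $1$--handle to $A$ along two $\pm$ arcs attaches an $R_\pm$--band to $S(A)$. The allowed forms $\beta$ make up a convex set. So by Gray's theorem, $S(A)$ depends only on the labeled surface $A$, relative to its boundary.

Cut $M$ along $S$. Let $a$ be the face of the part lying below $S$, and $d$ the face of the part lying above. Let $b$ and $c$ be the bottom and top of $V$. Then $M_V$ is formed using rectangles that join $a$ to $b$ and $c$ to $d$. Likewise $M\sqcup Z$ is formed using rectangles that join $a$ to $d$ and $c$ to $b$.

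Connect the $-$ arcs of the first pair of rectangles by a $1$--handle, and connect the $+$ arcs of the second pair. In both cases we get an octagon whose oriented boundary reads
\[
a,\ +,\ b,\ -,\ c,\ +,\ d,\ -.
\]
The two resulting contact manifolds are therefore the same.
\end{proof}

\subsection{A periodic model}\label{periodic}
Put $k=n-1$. By \cite{Bou} there are a contact form $\alpha$ and functions $f_1,f_2$ on $N$ such that $\alpha+f_1\,dx+f_2\,dy$ is a contact form on $N\times T^2$. For $N=S^1$ take $\alpha=d\theta$ and $(f_1,f_2)=(\cos\theta,\sin\theta)$. Changing the sign of $f_2$ if necessary, we may assume that this form is positive for the product orientation.

Call $1$--forms $(\eta_1,\eta_2,\beta)$ on a compact oriented surface $\Sigma$ \emph{admissible} if the $\eta_i$ are closed, $\eta_1\wedge\eta_2\ge0$, and $d\beta>0$ wherever $\eta_1\wedge\eta_2=0$. For fixed $\eta_i$ this is a convex condition on $\beta$. On $N\times\Sigma$ set
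\[
\Theta=\alpha+\delta(f_1\eta_1+f_2\eta_2)+\epsilon\beta.
\]
Then
\begin{align*}
\Theta\wedge(d\Theta)^k={}&k\epsilon\,\alpha\wedge(d\alpha)^{k-1}\wedge d\beta+\delta^2\,\Omega\wedge\eta_1\wedge\eta_2\\
&+k\epsilon\delta\,\beta\wedge(d\alpha)^{k-1}\wedge(df_1\wedge\eta_1+df_2\wedge\eta_2),
\end{align*}
where $\Omega$ is a top-degree form on $N$, positive by the choice of the $f_i$. Near the zeros of $\eta_1\wedge\eta_2$, the first term dominates the third once $\delta$ is small. Elsewhere the second term dominates once $\epsilon$ is small compared with $\delta^2$. So $\Theta$ is contact for such $\delta,\epsilon>0$, uniformly over compact families of admissible forms. If $d\beta>0$ everywhere, then $\Theta$ is contact for all small $\delta\ge0$ and all $\epsilon>0$.

We use three surfaces, each with a map to the cylinder $[0,1]\times S^1$. On each of them, $(\eta_1,\eta_2)$ is the pullback of $(dx,dy)$.
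\begin{itemize}
\item $O$ is the cylinder itself, with $\beta=0$.
\item $H$ is the cylinder with a disk replaced by a punctured torus. The map collapses the punctured torus to a point.
\item $U$ is the cylinder with an open disk removed. The map collapses a collar of this \emph{hole} to a point.
\end{itemize}
The maps are orientation-preserving local diffeomorphisms off the collapsed sets, and they are the identity near the two ends. On $H$ and $U$ choose $\beta$ to vanish near the ends, with $d\beta>0$ on the collapsed set. On $U$ we also require $\beta$ to be positive on the boundary of the hole.

Let $F$ be any Weinstein filling of $N$. Near the hole we have $\Theta=\alpha+\epsilon\beta$, so we can glue in $F\times S^1$ exactly as in $B_g(F)$. Glue the surfaces end to end in the cyclic order
\[
O,\ \underbrace{H,O,\ \dots,\ H,O}_{g\text{ pairs}},\ U,
\]
take the product with $N$, and glue in $F\times S^1$. Call the resulting contact manifold $T_g$, and call the hypersurfaces $F\times\{pt\}$ its pages.

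\begin{lemma}\label{model}
The constants $\delta,\epsilon$ can be chosen independently of $F$ and $g$ so that:
\begin{enumerate}
\item $T_0\cong B_1(F)$.
\item $T_g\#_FB_1(F)\cong T_{g+1}$, by a contactomorphism that takes a page to a page and is the identity over the first $O$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the base of $T_0$ is $\Sigma_1$. Deform $\beta$ linearly to a Liouville form, and then let $\delta$ decrease to $0$.

For (2), summing with $B_1(F)$ along a page attaches $\Sigma_1$ to the boundary of the hole by a $1$--handle. This replaces $U$ by a surface $U'$ whose collapsed set contains both the hole and a punctured torus, and on which $d\beta>0$. We connect the forms on $U'$ to those on the concatenation $HOU$, through admissible forms that are fixed near the two ends.

Let $\kappa\co HOU\to[0,3]\times S^1$ be the given map, and let $D$ be a disk containing the images of both collapsed sets. First deform $\beta$ linearly so that $d\beta>0$ on $\kappa^{-1}(D)$. Next compose $\kappa$ with a family of radial maps of nonnegative Jacobian that gradually collapses $D$ to a point, and shrink the length of the cylinder from $3$ to $1$. Throughout, $\eta_1\wedge\eta_2$ vanishes only in $\kappa^{-1}(D)$. We arrive at the forms $\eta_i$ of $U'$, and a last linear deformation matches the forms $\beta$.

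In both (1) and (2), $\beta$ stays positive on the boundary of the hole. So the deformations extend over $F\times S^1$, and the pages remain Weinstein hypersurfaces. Only two compact families of admissible forms are involved, and they do not depend on $F$ or $g$. Choose $\delta,\epsilon$ for these families and apply Gray's theorem.
\end{proof}

Fix such $\delta$ and $\epsilon$. By Theorem~\ref{cht}, approximate $N\times\{\frac12\}\times S^1$ by a Weinstein convex hypersurface $S$ in the interior of $N\times O$. Let $V$ be the part of $N\times(OHO)$ between the two copies of $S$. Then $T_g$ is obtained from $T_0$ by inserting $g$ copies of $V$ at $S$. Let $Z$ be $V$ with its top glued to its bottom, and let $E$ be the positive region of $S$ with a collar removed. \emph{The pair $(Z,E)$ does not depend on $F$.}

\subsection{Halving the genus}
\begin{proof}[Proof of Proposition~\ref{bound}]
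By Proposition~\ref{comm}, $(Z,E)\prec(B_0(E',\mu),E)$, where $\mu$ is a product of $h\ge1$ commutators in $G(E')$. Put $m=2h$, and apply Lemma~\ref{shift} to $E'$ to get $E^+\supset E'_0\sqcup\dots\sqcup E'_{m-1}$ and $\sigma$. Only now do we choose $F$: by $(*)$, there is a Weinstein filling $F$ of $N$ containing $E^+\sqcup F_0$.

The manifold $T_g$ contains two disjoint copies of $E$. The \emph{outer} copy lies in a parallel copy of $S$ over the first $O$, just below the inserted blocks. The \emph{inner} copy is $E\subset E'_0\subset F$ in a page. Let $M_g$ be the result of attaching an $E$--band along these two copies. By Lemma~\ref{model} and Lemma~\ref{rules}(4), $M_0$ is Weinstein fillable and
\[
M_g\cong M_0\#_FB_g(F).
\]
Since $M_0$ and $B_1(F)$ are fillable, we get
\begin{equation}\label{mono}
B_g(F_0)\prec B_g(F)\prec M_g\prec M_{g+1}.
\end{equation}

Apply Lemma~\ref{cut} to each of the $g$ copies of $V$ in $M_g$. This gives $M_g\prec M_0\#_E^gZ$, where the sums are along parallel copies of the outer $E$. By Lemma~\ref{rules}(3), these copies slide over the band to parallel copies of the inner $E$. Each of them then lies in its own page. Items (1), (5), (2) and (4) of Lemma~\ref{rules} now give
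\[
M_g\prec M_0\#_E^gZ\prec M_0\#_E^gB_0(F,\mu_0)\prec M_0\#_F^gB_0(F,\mu_0)=M_0\#_FB_0(F,\mu_0^g),
\]
where $\mu_i$ denotes the copy of $\mu$ on $E'_i$.

Take $g=mj$. By \eqref{bip} with $\phi=\mu^j$,
\[
\mu_0^{mj}=[u,\sigma]\,\mu_0^j\mu_1^j\cdots\mu_{m-1}^j.
\]
The map $\phi\mapsto\phi_0\cdots\phi_{m-1}$ is a homomorphism, and $\mu^j$ is a product of $hj$ commutators. So $\mu_0^{mj}$ is a product of $hj+1$ commutators in $G(F)$. By Lemma~\ref{rules}(6) and (1),
\[
M_{2hj}\prec M_0\#_FB_{hj+1}(F)=M_{hj+1}.
\]

For $g>2h+2$ put $j=\lceil g/2h\rceil$. Then $M_g\prec M_{2hj}\prec M_{hj+1}$, and $hj+1<g/2+h+1<g$. By induction and \eqref{mono}, $M_g\prec M_{2h+2}$ for every $g$. Take $Y=M_{2h+2}$.
\end{proof}

\section{Algebraic models}\label{alg}

This section is independent of Section~\ref{genus}. Its goal is the following result.

\begin{proposition}\label{powers}
For every $n\ge2$ there are a Weinstein domain $P^{2n-2}$ and $\nu\in G(P)$ such that every Weinstein domain $W^{2n}$ satisfies $\partial W\prec B_0(P,\nu^e)$ for some $e\ge1$.
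\end{proposition}

We regard a smooth affine variety as a Weinstein domain by intersecting it with a large ball.

\subsection{A cofinal family}
The next lemma is a holomorphic Pontryagin--Thom construction, in the spirit of the algebraic approximation used in \cite{LM}. For the facts from Stein theory see \cite{For}.

\begin{lemma}\label{cofinal}
There is an $n$--dimensional variety $X\subset\C^r$ with the following properties. Its closure $\overline X\subset\P^r$ is smooth and transverse to every intersection of coordinate hyperplanes, including the hyperplane at infinity. Every Weinstein domain $W^{2n}$ is a subdomain of
\[
X_d=\{x\in\C^r:(x_1^d,\dots,x_r^d)\in X\}
\]
for some $d\ge2$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the smooth affine variety of rank $n$ projectors on $\C^{2n+1}$, and let $\gamma$ be its tautological bundle. Let $Q$ be the total space of the sum of $\gamma$ and the normal bundle of $\Pi$ in the space of matrices. Then $Q$ is smooth and affine, and $TQ|_\Pi$ is stably isomorphic to $\gamma$.

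By resolution of singularities, $Q$ is the complement of a hyperplane in a smooth projective variety $\overline Q\subset\P^s$, see \cite[Section~4b]{Sei}. Increase $s$ so that $r:=s-\dim Q+n\ge2n+1$. For a generic linear embedding $\ell\co\P^r\to\P^s$, the variety $\overline X=\ell^{-1}(\overline Q)$ has the required transversality, by Bertini's theorem.

Let $\mathcal U_d$ be the set of polynomial maps $f\co\C^r\to\C^{s+1}$ of degree at most $d$ whose homogenization in degree $d$ is a morphism $\bar f\co\P^r\to\P^s$ that is transverse to $\overline Q$, and whose restriction to the hyperplane at infinity is also transverse to $\overline Q$. This set is Zariski open in a vector space, hence connected. It contains $\ell(1,x_1^d,\dots,x_r^d)$, because the power map is a local diffeomorphism on each coordinate stratum. The varieties $\bar f^{-1}(\overline Q)$, $f\in\mathcal U_d$, form a smooth family transverse to the hyperplane at infinity. So their affine parts $V_f$ are all Weinstein homotopic to $X_d$.

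Make $W$ Stein, and embed the interior $W^\circ$ of a slightly larger domain properly in $\C^{2n+1}\subset\C^r$. A holomorphic splitting of the normal sequence in $\C^{2n+1}$ gives a holomorphic map $\psi\co W^\circ\to\Pi\subset Q$ with $\psi^*\gamma=TW^\circ$.

Since $\mathcal O(1)$ is trivial on $Q$, the map $\psi$ lifts to a map $\hat\psi$ into the smooth part of the affine cone $\widehat Q\subset\C^{s+1}$ over $\overline Q$. The pullback by $\hat\psi$ of the normal bundle of $\widehat Q$ has rank $r-n>n$ and is stably inverse to $TW^\circ$. The same is true of the normal bundle of $W^\circ$ in $\C^r$. As $W^\circ$ has the homotopy type of an $n$--complex, these two bundles are isomorphic. By the Oka--Grauert principle they are holomorphically isomorphic.

By Cartan's Theorem~B there is an entire map $f_0\co\C^r\to\C^{s+1}$ that extends $\hat\psi$ and whose derivative induces this isomorphism. Thus $f_0$ is transverse to $\widehat Q$ along $W^\circ$, and $f_0^{-1}(\widehat Q)$ coincides with $W^\circ$ near $W^\circ$.

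Choose a ball $B$ that contains $W$ in its interior and whose boundary is transverse to $W^\circ$. For large $d$ we can approximate $f_0$ near $B$ by some $f\in\mathcal U_d$. Then a union of components of $V_f\cap B$ is a small deformation of $W^\circ\cap B$. Hence $W\subset W^\circ\cap B\subset V_f\simeq X_d$ are inclusions of subdomains.
\end{proof}

\subsection{Removing the exponents}
The variety $X_d$ grows with $d$ in $r$ directions. We trade all but one of these for a fixed amount of genus.

Let $p_j\co C_j\to\C$, $1\le j\le r$, be finite maps, where each $C_j$ is $\C$ or an elliptic curve minus a point. Put
\[
V(p_1,\dots,p_r)=\{x\in C_1\times\dots\times C_r:(p_1(x_1),\dots,p_r(x_r))\in X\},
\]
and write $z_j=p_j(x_j)$ and $\rho=\sum|z_j|^2$. A \emph{slice} is an intersection $X\cap\{z_j=w_j,\ j\in J\}$, and it is \emph{regular} if the intersection is transverse. Let $x\in V=V(p_1,\dots,p_r)$, and let $J$ be the set of $j$ for which $p_j$ is critical at $x_j$. If the corresponding slice is regular at the image of $x$, then $V$ is smooth at $x$, and the image of $T_xV$ contains the tangent space of the slice.

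\begin{lemma}\label{tame}
For every $K$ there is $R$ with the following property. Suppose all critical values of the $p_j$ have modulus at most $K$. Then on $\{\rho\ge R\}$ the variety $V$ is smooth and $\rho$ has no critical points. The same is true for each fiber of $x_k\co V\to C_k$ on which $|z_k|\le K$, and $x_k$ is a submersion at these points.
\end{lemma}

\begin{proof}
Let $Z_0,\dots,Z_r$ be homogeneous coordinates, with $z_j=Z_j/Z_0$. The closure of a slice is cut out by $Z_j=w_jZ_0$, $j\in J$. At infinity these equations reduce to $Z_0=Z_j=0$, to which $\overline X$ is transverse. By compactness, all slices with $|w_j|\le K$ are regular outside one ball, and there they are transverse to the spheres $\{\rho=\text{const}\}$. Apply the observation above, adding $k$ to $J$ in the case of a fiber.
\end{proof}

We perturb $\rho$ slightly to make it strictly plurisubharmonic, without further mention. Suppose $V$ is smooth. The map $x_k$ has finitely many critical values, so by Lemma~\ref{tame} it has finitely many critical points. For $K$ large and $R\gg K$, it makes $\{|z_k|\le K,\ \rho\le R\}$ a Stein fibration with isolated singularities, none on the horizontal boundary. The local monodromy at each singularity is a positive word supported in its Milnor fiber.

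The boundary of this domain is $B_g(F,\phi)$, where $F$ is the fiber, $g$ is the genus of $C_k$, and $\phi$ is the boundary monodromy; see \cite[Section~6]{GP}. These domains and the large balls of $V$ are subdomains of one another, for suitable choices of the radii. So
\begin{equation}\label{bdry}
\partial V\prec B_g(F,\phi)\prec\partial V.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{powers}]
Let $\wp$ be the Weierstrass function of a once-punctured elliptic curve, so $\wp$ has degree $2$. Choose translates $\wp_j=\wp+c_j$, $2\le j\le r$, such that a slice is regular whenever each of its $w_j$ is $0$ or, for $j\ge2$, a critical value of $\wp_j$. This can be done one $j$ at a time, because $z_j$ has only finitely many critical values on each regular slice.

Let $\Delta$ be the finite set of critical values of $z_1$ on those of these slices that have $1\notin J$. Note that $0\notin\Delta$. Call a nonconstant polynomial $q$ \emph{good} if its critical values avoid $\Delta$. If $q$ is good, then $V(q,p_2,\dots,p_r)$ is smooth whenever each $p_j$ is $\wp_j$ or a power of $x$. None of these choices depends on $d$.

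We claim that for every good $q$, every $d\ge2$ and every $2\le k\le r$, there is a good $q^+$ with
\begin{multline}\label{step}
\partial V(q,\wp_2,\dots,\wp_{k-1},x^d,x^d,\dots,x^d)\\
\prec\partial V(q^+,\wp_2,\dots,\wp_{k-1},\wp_k,x^d,\dots,x^d).
\end{multline}

Let $U$ be the variety on the left with $p_k$ replaced by the identity. Let $F$ be the fiber of $z_k\co U\to\C$ over a regular value $c$, and let $\phi$ be the total monodromy. By \eqref{bdry}, the left side of \eqref{step} is cobordant to $B_0(F,\phi^d)$.

Choose $K$ larger than $|c|$ and than the moduli of all critical values of $z_k$ and of the $p_j$. Take $R$ from Lemma~\ref{tame}, and let $U_R=U\cap\{\rho\le R\}$. Then $\phi$ is the monodromy of $U_R$ over $\{|z_k|\le K\}$.

Put $q^+(x)=q(x^d-A)$, where $A$ is a large positive number. The critical values of $q^+$ are those of $q$ together with $q(-A)$. So we can choose $A$ such that
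\begin{itemize}
\item $q^+$ is good;
\item $|x_1|<A$ on $U_R$;
\item every number of modulus $A$ is a regular value of $x_1$ on $F$.
\end{itemize}
Define $U^+$, $F^+$ and $\phi^+$ as above, using $q^+$ in place of $q$. Thus $U^+$ and $F^+$ are the cyclic branched covers $x_1=x^d-A$ of $U$ and $F$. The part of $U^+$ where $\rho\le R$ consists of $d$ copies of $U_R$, compatibly with $z_k$. In particular, $F^+$ contains $d$ disjoint copies of $F$ as a subdomain. Let $\phi_0,\dots,\phi_{d-1}$ be the corresponding copies of $\phi$. We need two facts.

First, $\phi^+=\phi_0\cdots\phi_{d-1}w$ for a positive word $w$. To see this, take a distinguished system of paths for $U$, and perturb and extend it to one for $U^+$. The singular points in the $i$th copy of $U_R$ contribute $\phi_i$. The remaining singular points contribute positive words, which can be moved to the right by conjugation.

Second, there is $\sigma\in G(F^+)$ that shifts the copies of $F$ as in Lemma~\ref{shift}. The proof is the same, using the covers $x_1=x^d-a$ of $F$ for $|a|\le A$. They are smooth for $|a|=A$. The critical values of $q(x^d-a)$ are bounded for $|a|\le A$, so by Lemma~\ref{tame} their boundaries form a smooth family over the whole disk.

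By \eqref{bip}, $\phi_0^d=[u,\sigma]\phi_0\cdots\phi_{d-1}$. Multiplying on the right by the positive word $w\phi^+$ gives $[u,\sigma](\phi^+)^2$. So Lemma~\ref{rules}(5) and (6) yield
\[
B_0(F,\phi^d)\prec B_0\bigl(F^+,[u,\sigma](\phi^+)^2\bigr)\prec B_1\bigl(F^+,(\phi^+)^2\bigr).
\]
The variety on the right of \eqref{step} is the pullback of $U^+$ by $\wp_k$. It fibers over a punctured torus with fiber $F^+$ and boundary monodromy $(\phi^+)^2$. So \eqref{bdry} proves the claim.

Given $W$, Lemma~\ref{cofinal} gives $\partial W\prec\partial X_d=\partial V(x^d,\dots,x^d)$. The polynomial $x^d$ is good. Applying \eqref{step} for $k=2,\dots,r$ gives
\[
\partial W\prec\partial V(q,\wp_2,\dots,\wp_r)
\]
for some good $q$. This last variety is the pullback by $q$ of the fibration $z_1\co V(\id,\wp_2,\dots,\wp_r)\to\C$, which does not depend on $W$. Let $P$ and $\nu$ be the fiber and total monodromy of that fibration. By \eqref{bdry}, $\partial W\prec B_0(P,\nu^{\deg q})$.
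\end{proof}

\section{Maximal contact manifolds}

\subsection{Weinstein cobordisms}
\begin{proof}[Proof of Theorem~\ref{main}]
We use induction on $n$, so we may assume $(*)$. Take $P$ and $\nu$ from Proposition~\ref{powers}. By Proposition~\ref{comm}, there are $F_0\supset P$ and a product $c\in G(F_0)$ of some number $h$ of commutators such that $(B_0(P,\nu),P)\prec(B_0(F_0,c),P)$. By Lemma~\ref{rules}, for every $e\ge1$,
\begin{align*}
B_0(P,\nu^e)=B_0(P)\#_P^eB_0(P,\nu)&\prec B_0(F_0)\#_P^eB_0(F_0,c)\\
&\prec B_0(F_0,c^e)\prec B_{he}(F_0).
\end{align*}
Let $Y$ be given by Proposition~\ref{bound} for this $F_0$. It is connected and Weinstein fillable, hence Stein fillable. For any contact $(2n-1)$--manifold $M$, Theorem~\ref{tofill} and Proposition~\ref{powers} provide $W$ and $e$ with
\[
M\prec\partial W\prec B_0(P,\nu^e)\prec B_{he}(F_0)\prec Y.\qedhere
\]
\end{proof}

\subsection{Surgeries, fillings, and caps}
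\begin{proof}[Proof of Theorem~\ref{surgery}]
A Weinstein handle of positive index changes the convex boundary by an isotropic surgery, and this surgery is undone by a coisotropic surgery on the belt sphere \cite[Section~3.3]{CE}. After canceling $0$--handles against $1$--handles, a Weinstein filling of $Y$ has a single $0$--handle. So $Y$ is obtained from the standard sphere by isotropic surgeries.

If $M$ is connected and nonempty, then a Weinstein cobordism from $M$ to $Y$ is connected, and all its $0$--handles can be canceled. Undoing the remaining handles in reverse order produces $M$ from $Y$ by coisotropic surgeries.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{fillings}]
Given $W$, attach to it a Weinstein cobordism from $\partial W$ to $Y$. This gives a filling $W'$ of $Y$ containing $W$. Since $H_{n+1}(W',W)=0$, we have $b_n(W')\ge b_n(W)$. Attaching a cobordism from $Y\sqcup\partial W$ to $Y$ to the top of $([0,1]\times Y)\sqcup W$ gives the cobordism from $Y$ to itself.

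For (2), the Stein fillable manifold $Y$ has a cap $C$ by the theorem of Lisca and Mati\'c \cite{LM}. Glue $C$ to the cobordisms of Theorem~\ref{main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Avd} R.~Avdek, \emph{Liouville hypersurfaces and connect sum cobordisms}, J. Symplectic Geom. 19 (2021); arXiv:1204.3145.

\bibitem{BKM} R.~\.I. Baykur, M.~Korkmaz, and N.~Monden, \emph{Sections of surface bundles and Lefschetz fibrations}, Trans. Amer. Math. Soc. 365 (2013).

\bibitem{BMV} R.~\.I. Baykur, N.~Monden, and J.~Van Horn-Morris, \emph{Positive factorizations of mapping classes}, Algebr. Geom. Topol. 17 (2017).

\bibitem{BVHM} R.~\.I. Baykur and J.~Van Horn-Morris, \emph{Families of contact 3-manifolds with arbitrarily large Stein fillings}, with an appendix by S.~Lisi and C.~Wendl, J. Differential Geom. 101 (2015).

\bibitem{Bou} F.~Bourgeois, \emph{Odd dimensional tori are contact manifolds}, Int. Math. Res. Not. (2002).

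\bibitem{BCS} J.~Bowden, D.~Crowley, and A.~Stipsicz, \emph{The topology of Stein fillable manifolds in high dimensions II}, Geom. Topol. 19 (2015).

\bibitem{BCHH} J.~Breen, A.~Christian, K.~Honda, and Y.~Huang, \emph{Convex hypersurface theory in contact topology}, arXiv:1907.06025.

\bibitem{BHH} J.~Breen, K.~Honda, and Y.~Huang, \emph{The Giroux correspondence in arbitrary dimensions}, arXiv:2307.02317.

\bibitem{BIP} D.~Burago, S.~Ivanov, and L.~Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. 52 (2008).

\bibitem{CiEl} K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and back}, AMS Colloquium Publications 59, 2012.

\bibitem{CE} J.~Conway and J.~B. Etnyre, \emph{Contact surgery and symplectic caps}, arXiv:1811.00387.

\bibitem{DG} F.~Ding and H.~Geiges, \emph{A Legendrian surgery presentation of contact 3-manifolds}, Math. Proc. Cambridge Philos. Soc. 136 (2004).

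\bibitem{EH} J.~B. Etnyre and K.~Honda, \emph{On symplectic cobordisms}, Math. Ann. 323 (2002).

\bibitem{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{For} F.~Forstneri\v c, \emph{Stein manifolds and holomorphic mappings}, 2nd ed., Springer, 2017.

\bibitem{Gir} F.~Gironella, \emph{On some examples and constructions of contact manifolds}, Math. Ann. 376 (2020).

\bibitem{G91} E.~Giroux, \emph{Convexit\'e en topologie de contact}, Comment. Math. Helv. 66 (1991).

\bibitem{G02} E.~Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proceedings of the ICM, Beijing, 2002.

\bibitem{GP} E.~Giroux and J.~Pardon, \emph{Existence of Lefschetz fibrations on Stein and Weinstein domains}, Geom. Topol. 21 (2017).

\bibitem{Laz} O.~Lazarev, \emph{Maximal contact and symplectic structures}, J. Topol. 13 (2020); arXiv:1810.11728.

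\bibitem{LM} P.~Lisca and G.~Mati\'c, \emph{Tight contact structures and Seiberg--Witten invariants}, Invent. Math. 129 (1997).

\bibitem{McD} D.~McDuff, \emph{Symplectic manifolds with contact type boundaries}, Invent. Math. 103 (1991).

\bibitem{MZ} A.~Moreno and Z.~Zhou, \emph{A landscape of contact manifolds via rational SFT}, arXiv:2012.04182.

\bibitem{Oba} T.~Oba, \emph{Higher-dimensional contact manifolds with infinitely many Stein fillings}, Trans. Amer. Math. Soc. 370 (2018).

\bibitem{Sei} P.~Seidel, \emph{A biased view of symplectic cohomology}, Current Developments in Mathematics 2006, International Press, 2008.

\bibitem{Zhou} Z.~Zhou, \emph{A note on contact manifolds with infinite fillings}, arXiv:2304.11804.

\end{thebibliography}

\end{document}
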